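\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\al}{\alpha}
\newcommand{\lsm}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[NLS on compact four-manifolds]{Global well-posedness for the nonlinear Schr\"odinger equation on compact manifolds: four-dimensional case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing equation
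\[
i\partial_tu+\Delta u=|u|^\al u
\]
on a compact Riemannian manifold. For arbitrary geometry, its global theory in the energy space has been confined to dimensions at most three.

We prove unconditional global well-posedness in $H^1$ on every compact four-manifold for $0<\al\le1$. On $\Sp^4$, and on every Zoll four-manifold, we cover the whole energy-subcritical range $0<\al<2$. In both cases $H^2$ regularity persists, and the flow is Lipschitz in $L^2$ on sets of bounded energy. This Lipschitz property fails for some subcritical powers on every sphere of dimension at least five. The proof treats the difference of two solutions as a linear wave in a rough potential. It combines a splitting normal form with the regularity of that potential in time.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth compact Riemannian manifold of dimension $d$, without boundary. This paper concerns the Cauchy problem
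\begin{equation}\label{NLS}
\left\{\begin{aligned}
&i\partial_tu+\Delta u=|u|^\al u,\\
&u(0)=u_0\in H^1(M),
\end{aligned}\right.
\end{equation}
where $u:\R\times M\to\mathbb C$, $\al>0$, and $\Delta$ is the Laplace--Beltrami operator.

The equation is a basic model for nonlinear waves in a confined, inhomogeneous medium. It formally conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int_M|\nabla u|^2+\frac1{\al+2}\int_M|u|^{\al+2}.
\]
Compactness therefore gives global weak solutions. The problem is to decide whether they are unique, depend continuously on the data, and keep their regularity. On a general manifold, the Euclidean Strichartz estimates at frequency $N$ are available only for times of order $N^{-1}$. This leads to two kinds of thresholds.

{\bf Critical indices for the power.} The energy-critical power is $\al=\frac4{d-2}$. A second index is $\al=\frac2{d-2}$, the largest power for which $u\in H^1$ implies $|u|^\al u\in L^2$. Up to this power, the energy controls the effect of the nonlinearity on frequency $N$ during a time $N^{-1}$. For $d=4$ the two indices are $2$ and $1$.

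{\bf Critical dimension.} A wave packet of frequency $N$, diameter $N^{-1/2}$ and unit energy stays coherent for a time $N^{-1}$. Its height is $N^{\frac d4-1}$. Hence $d=4$ is borderline for every power, however small.

Let us recall what is known. Burq, G\'erard and Tzvetkov \cite{BGT04} proved global well-posedness in $H^1$ on all compact surfaces for defocusing polynomial nonlinearities. They also solved the cubic equation globally on all compact three-manifolds, which is the case $\al=\frac2{d-2}$. On $\Sp^3$ they reached subquintic nonlinearities \cite{BGT05b}, and the quintic equation was treated in \cite{Herr,PTW}. On flat tori, the theory begun by Bourgain \cite{Bou} now includes critical and non-algebraic powers in high dimensions \cite{HTT,KK,Kwak}. For recent work on general powers on $\Sp^2$, see \cite{QSZZ}. In the negative direction, the flow need not be uniformly continuous on bounded sets of $H^1(\Sp^6)$, even for subcritical nonlinearities \cite{BGT02}.

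The four-dimensional problem is discussed by G\'erard \cite{Ger} and by G\'erard and Pierfelice \cite{GP}, whose paper is the closest to the present one. The method of \cite{BGT04} requires data in $H^s$ with $s>\frac32$, and it does not improve when the power is lowered below the cubic one. On $\Sp^4$, bilinear estimates give a local theory for the cubic equation only when $s>1$. In \cite{GP} the energy space is reached for Hartree-type nonlinearities, and for quadratic polynomials in $(u,\bar u)$ with zonal data on $\Sp^4$. To our knowledge, well-posedness of \eqref{NLS} in $H^1$ was not known for any $\al>0$, either on a general four-manifold or on $\Sp^4$.

We approach this problem through the method of Bai, Lian and Wu \cite{BLW}, who determined the optimal regularity for the linear Schr\"odinger equation on $\R^d$ with a rough potential.

\subsection{Main results}
An \emph{energy solution} on an interval $I$ is a function $u\in L^\infty(I;H^1)$ which solves the equation in distributions. For subcritical $\al$ it belongs to $W^{1,\infty}(I;H^{-1})$. Hence it is continuous in $L^2$ and weakly continuous in $H^1$.

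\begin{definition}[Well-posedness]
We call \eqref{NLS} unconditionally globally well-posed in $H^1$ if the following hold.
\begin{enumerate}
\item Each $u_0\in H^1$ gives a solution $u\in C(\R;H^1)$ with constant mass and energy.
\item Every energy solution with initial value $u_0$ is a restriction of $u$.
\item The map $u_0\mapsto u$ is continuous from $H^1$ to $C([-T,T];H^1)$ for every $T$.
\end{enumerate}
\end{definition}

Uniqueness will come from a Lipschitz estimate in $L^2$. We first show that above dimension four no such estimate holds throughout the subcritical range.

\begin{thm}\label{thm:neg}
Let $d\ge5$, $M=\Sp^d$, $\frac2{d-3}<\al<\frac4{d-2}$ and $t>0$. There are global energy solutions $u_n,u_n'$, tending to zero in $L^\infty(\R;H^1)$, such that
\[
\frac{\|u_n(t)-u_n'(t)\|_{L^2}}{\|u_n(0)-u_n'(0)\|_{L^2}}\longrightarrow\infty.
\]
\end{thm}

The next two theorems are the main results.

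\begin{thm}\label{thm:gen}
Let $M$ be any compact four-manifold and $0<\al\le1$. Then \eqref{NLS} is unconditionally globally well-posed in $H^1$. Moreover, for each $R$ there is $c=c(M,\al,R)$ with the following properties.
\begin{enumerate}
\item[(i)] Two solutions whose data have $H^1$ norm at most $R$ satisfy
\[
\|u(t)-u'(t)\|_{L^2}\le2e^{c|t|}\|u(0)-u'(0)\|_{L^2},\qquad t\in\R.
\]
\item[(ii)] If $u_0\in H^2$ and $\|u_0\|_{H^1}\le R$, then $u\in C(\R;H^2)\cap C^1(\R;L^2)$ and
\[
\|u(t)\|_{H^2}\le C(\|u_0\|_{H^2})\,e^{c|t|}.
\]
\end{enumerate}
\end{thm}

Recall that $M$ is a Zoll manifold if all its geodesics are closed with the same minimal period.

\begin{thm}\label{thm:zoll}
If $M=\Sp^4$, or more generally if $M$ is a Zoll four-manifold, then all conclusions of Theorem \ref{thm:gen} hold for $0<\al<2$.
\end{thm}

The table summarizes the situation for $d=4$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
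\begin{tabular}{|c|c|c|}
\hline
 & $0<\al\le1$ & $1<\al<2$\\ \hline
arbitrary $M$ & globally well-posed & not decided here\\ \hline
$\Sp^4$, Zoll manifolds & globally well-posed & globally well-posed\\ \hline
\end{tabular}
\end{center}

\begin{remark}
(1) Theorem \ref{thm:gen} includes the endpoint $\al=\frac2{d-2}$. It is thus the four-dimensional counterpart of the cubic theorem of \cite{BGT04}. The undecided entry corresponds to supercubic powers on a general three-manifold. We make no claim about the energy-critical power $\al=2$.

(2) The short-time Lipschitz estimate does not use the sign of the nonlinearity. Energy solutions of the focusing equation are therefore unique in the same ranges.
\end{remark}

\subsection{Difficulty and ideas of proof}
The difference $w=u_1-u_2$ of two solutions satisfies
\[
i\partial_tw+\Delta w=aw+b\bar w,\qquad a,b\in L^\infty_tL^{4/\al}_x,\quad a\ \text{real}.
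\]
In dimension three, the potentials fail to be in $L^1_tL^\infty_x$ by at most a logarithm, and this is what \cite{BGT04} exploits. In dimension four, the Strichartz estimates miss this space by half a derivative. We proceed as follows.

$\bullet$ \textit{Splitting normal form.} Since $a$ is real, only $\iint\bar b\,w^2$ affects the $L^2$ norm of $w$. The function $b$ has no multilinear expansion, so there is no full resonance function to divide by as in \cite{Sha,BIT}. We use instead the splitting idea of \cite{BLW}: integrate by parts with one part of the phase, whose inverse is a simple operator, and let the derivative fall on the rest. Here that part is the sum $\lambda_1+\lambda_2$ of the eigenvalues carried by the two factors $w$. Its inverse is
\[
\frac1{\lambda_1+\lambda_2}=\int_0^\infty e^{-s\lambda_1}e^{-s\lambda_2}\,ds,
\]
which is expressed by the heat semigroup on any manifold.

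$\bullet$ \textit{Regularity in time.} After this step, the frequency $N$ of $w$ interacts at leading order only with the increments of $b$ over times $N^{-2}$. These are controlled by the time increments of $u_1,u_2$. The resulting gain is $N^{-2\al/3}$, and the two Strichartz estimates for $w$ lose exactly $N^{2\al/3}$. The dyadic sum still converges, because the three factors lie in complementary sequence spaces. As in \cite{BLW}, we then obtain $H^2$ regularity from $\partial_tu$ and the elliptic equation.

Differentiating in time rather than in space goes back to Kato \cite{Kato}; see \cite{Pec,PT} for fractional versions. Modified energies built from time derivatives were used on manifolds in \cite{PTV}. Space-time Besov regularity of a non-algebraic coefficient was used on tori in \cite{KK}.

$\bullet$ \textit{Iterative improvement of the time scale.} For $\al>1$, the energy only shows that frequency $N$ behaves linearly for a time $N^{-\al}$. On a Zoll manifold we prove that linear behavior for times $N^{-\beta}$ implies the same for times $N^{-\beta'}$ whenever $\beta'>\al\beta/2$. Since $\al<2$, iteration makes $\beta$ arbitrarily small. The normal form absorbs the remaining loss. The combination of frequency-dependent time scales with an energy estimate is inspired by \cite{KT,IKT}.

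\subsection{Organization of the paper}
Section 2 fixes notation and collects linear estimates. Theorem \ref{thm:neg} is proved in Section 3. Section 4 contains the normal form decomposition. Theorems \ref{thm:gen} and \ref{thm:zoll} are proved in Sections 5 and 6.

\section{Preliminary}

\subsection{Notations}
Except in Section 3, $d=4$. Put $f(z)=|z|^\al z$ and $A=1-\Delta$. Replacing $u$ by $e^{-it}u$ turns \eqref{NLS} into
\begin{equation}\label{eq:A}
i\partial_tu=Au+f(u).
\end{equation}
The letters $K,L,N$ denote numbers in $\{1,2,4,\dots\}$. We use the orthogonal projections $P_N=\one_{[N^2,4N^2)}(A)$ and their sums $P_{\le N}$, $P_{<N}$, $P_{>N}$. We write
\[
\|g\|_q=\|g\|_{L^q(M)},\qquad\|g\|_{H^s}=\|A^{s/2}g\|_2,\qquad\delta_\tau g(t)=g(t+\tau)-g(t).
\]
Implicit constants may depend on $M$, on fixed exponents, and on the bound $R$ introduced in Section 4. They never depend on frequencies or on the length of a time interval. The exponent $\epsilon>0$ is arbitrarily small and may change between lines.

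\subsection{Basic lemmas}
The first lemma follows from the Gagliardo--Nirenberg inequalities and duality.

\begin{lem}[Bernstein estimates]\label{lem:B}
For $2\le q\le\infty$,
\[
\|P_{\le N}g\|_q+N^{-1}\|\nabla P_{\le N}g\|_q\lsm N^{2-\frac4q}\|g\|_2,\qquad
\|P_{\le N}g\|_2\lsm N^{2-\frac4q}\|g\|_{q'}.
\]
\end{lem}

\begin{lem}[Semiclassical Strichartz estimate, {\cite[Proposition 2.9]{BGT04}}]\label{lem:BGT}
If $J$ is an interval with $|J|\le N^{-1}$, then $\|e^{-itA}P_N\phi\|_{L^3(J\times M)}\lsm\|\phi\|_2$.
\end{lem}

We need a consequence that keeps track of summability in $N$.

\begin{lem}\label{lem:S}
Let $2\le r\le3$, $g\in L^\infty_tL^2_x$ and $F=(i\partial_t-A)g\in L^\infty_tH^{-1}_x$. Set
\[
\Theta_N(g)(t)=\|P_Ng(t)\|_2+N^{-1}\|P_NF(t)\|_2.
\]
If $N|J|$ is a positive integer, then
\begin{equation}\label{S1}
\|P_Ng\|_{L^r(J\times M)}\lsm N^{1-\frac2r}\|\Theta_N(g)\|_{L^r(J)}.
\end{equation}
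For every bounded interval $J$,
\begin{equation}\label{S2}
\sum_N\|\Theta_N(g)\|_{L^r(J)}^r\lsm|J|\big(\|g\|_{L^\infty_tL^2_x}+\|F\|_{L^\infty_tH^{-1}_x}\big)^r.
\end{equation}
\end{lem}

\begin{proof}
Let $|J'|=N^{-1}$. Interpolating Lemma \ref{lem:BGT} with the trivial $L^2$ bound gives
\[
\|e^{-itA}P_N\phi\|_{L^r(J'\times M)}\lsm N^{1-\frac3r}\|\phi\|_2.
\]
Apply Duhamel's formula from a time $t_0\in J'$ and average over $t_0$. This yields
\[
\|P_Ng\|_{L^r(J'\times M)}\lsm N^{2-\frac3r}\int_{J'}\Theta_N(g)\,dt\le N^{1-\frac2r}\|\Theta_N(g)\|_{L^r(J')}.
\]
Summing $r$-th powers over a partition of $J$ gives \eqref{S1}. Estimate \eqref{S2} follows at each time from $\ell^2\subset\ell^r$ and orthogonality.
\end{proof}

The remaining three lemmas are used only in Section 6.

\begin{lem}[Cluster estimates, {\cite{Sog}, \cite[Theorem 3]{BGT05b}}]\label{lem:cl}
Fix $C_0$. For integers $k\ge0$, let $\Pi_k$ be a spectral projection of $\sqrt{-\Delta}$ onto a subset of $[k-C_0,k+C_0]$. Then, for $\frac{10}3\le r\le\infty$,
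\[
\|\Pi_k\phi\|_r\lsm\jb k^{\frac32-\frac4r}\|\phi\|_2,\qquad
\|\Pi_k\phi\,\Pi_l\psi\|_2\lsm\min(\jb k,\jb l)\|\phi\|_2\|\psi\|_2.
\]
\end{lem}

\begin{lem}[Zoll spectrum, \cite{Wei,CdV}]\label{lem:Z}
If $M$ is Zoll with period $2\pi$, there is an integer $\gamma\ge0$ such that the spectrum of $-\Delta$ lies within a bounded distance of the numbers $\mu_k=(k+\gamma/4)^2$, $k\ge0$.
\end{lem}

Let $I=[t_-,t_+)$. For a right-continuous $g:I\to L^2$, put $\tilde g(t)=e^{itA}g(t)$ and
\[
\|g\|_{V(I)}=\sup_I\|g(t)\|_2+\sup_{t_0<\dots<t_n\text{ in }I}\Big(\sum_j\|\tilde g(t_{j+1})-\tilde g(t_j)\|_2^2\Big)^{\frac12}.
\]
A \emph{$q$-atom} is a finite sum $\sum_j\one_{[t_j,t_{j+1})}(t)e^{-itA}\phi_j$, with $t_j$ increasing and $\sum_j\|\phi_j\|_2^q\le1$. A $2$-atom has $V(I)$ norm at most $3$ on every interval.

\begin{lem}[{\cite[Corollary 2.6]{HHK}}]\label{lem:UV}
Let $2<q<\infty$. On $I$, any $g$ with finite $V(I)$ norm is a sum $\sum_nc_ng_n$ of multiples of $q$-atoms, with $\sum_n|c_n|\lsm_q\|g\|_{V(I)}$.
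\end{lem}

\section{Higher-dimensional case: the proof of Theorem \ref{thm:neg}}

We use the decoherence of nonlinear phases, as in \cite{BGT02}. Our solutions are exact standing waves close to zonal harmonics.

Let $r=\al+2$ and $\sigma=\frac{d-1}2-\frac dr$. The assumptions give
\[
r>\frac{2d}{d-1},\qquad0<\sigma<\frac12,\qquad\sigma r>\al.
\]
Let $Y_l$ be the real, $L^2$-normalized zonal harmonic with eigenvalue $\lambda_l=l(l+d-1)$. At distance $\vartheta$ from the nearer pole, the classical bounds are $|Y_l|\lsm\min(\jb l,\vartheta^{-1})^{(d-1)/2}$, with comparability for $\jb l\vartheta$ small. Hence $n_l:=\|Y_l\|_r\sim\jb l^\sigma$.

Fix $\nu>0$, take $k$ large, and define $\mu>0$ by $\mu^\al n_k^r=\nu$. We seek a solution
\[
u=\mu e^{-i(\lambda_k+\theta)t}(Y_k+\psi),
\]
with $\psi$ real, zonal and orthogonal to $Y_k$. The equation becomes
\begin{equation}\label{LS}
\theta=\mu^\al\int f(Y_k+\psi)Y_k,\qquad
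\psi=-\sum_{l\ne k}\frac{\mu^\al\int f(Y_k+\psi)Y_l}{\lambda_l-\lambda_k-\theta}\,Y_l.
\end{equation}
Consider the right-hand sides on the convex set where $|\theta|\le2^r\nu$ and $\|\psi\|_r\le n_k$. The first is at most $2^{r-1}\nu$ in modulus. For large $k$, the coefficient of $Y_l$ in the second is
\[
O\Big(\frac{\nu\,n_l}{n_k\,|l-k|(l+k)}\Big).
\]
Since $2\sigma<1$, the series converges in $L^r$, uniformly on this set. Its sum $\psi^*$ satisfies
\[
\|\psi^*\|_r\lsm\nu n_k\frac{\log k}k,\qquad\|\psi^*\|_2\lsm\frac\nu k,\qquad\|\psi^*\|_{H^1}\lsm\nu.
\]
For large $k$ we thus have a continuous compact map of the set into itself. Schauder's theorem gives a solution of \eqref{LS}. As $k\to\infty$ we have $\|\psi\|_r/n_k\to0$, so $\theta\to\nu$. Also
\[
\|u\|_{L^\infty_tH^1_x}\lsm_\nu\mu k\lsm_\nu k^{1-\sigma r/\al}\to0.
\]

Let $u'$ be the solution with the same $k$ and with $\nu'=\nu+\pi/t$. Then
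\[
\lim_{k\to\infty}\frac{\|u(t)-u'(t)\|_2}{\|u(0)-u'(0)\|_2}=\frac{(\nu')^{1/\al}+\nu^{1/\al}}{(\nu')^{1/\al}-\nu^{1/\al}}.
\]
The right-hand side tends to infinity with $\nu$. A diagonal choice of $\nu$ and $k$ proves the theorem.\qed

\section{Resonant and non-resonant decomposition}

In this section $0<\al<2$ and $0<T\le1$. Let $u_1,u_2$ satisfy, on $[0,T]$,
\begin{equation}\label{setting}
i\partial_tu_j=Au_j+f(u_j)+e_j,\qquad\|u_j\|_{L^\infty_tH^1_x}+\|e_j\|_{L^\infty_tL^2_x}\le R.
\end{equation}
Nonzero sources $e_j$ will be needed only at the end of Section 6. We always extend $u_j$ to $t\in\R$ by the linear flow of $A$, which preserves the $H^1$ bound.

Put $w=u_1-u_2$, $e=e_1-e_2$ and $u_\theta=\theta u_1+(1-\theta)u_2$. Then
\begin{equation}\label{weq}
i\partial_tw=Aw+F,\qquad F=\one_{[0,T]}(aw+b\bar w+e),
\end{equation}
where
\[
a=\Big(1+\frac\al2\Big)\int_0^1|u_\theta|^\al\,d\theta,\qquad
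b=\frac\al2\int_0^1|u_\theta|^{\al-2}u_\theta^2\,d\theta.
\]
Both coefficients are bounded in $L^\infty_tL^{4/\al}_x$, because $H^1\subset L^4$. As functions of $z=(u_1,u_2)\in\mathbb C^2$, they are $\al$-H\"older if $\al\le1$. If $\al>1$, they are $C^1$ with gradient $O(|z|^{\al-1})$.

Define
\[
D=\|w\|_{L^\infty_tL^2_x}+\|e\|_{L^1([0,T];L^2)},\qquad\cQ(t)=\int_0^t\!\!\int_M\bar b\,w^2.
\]
Since $w\in L^\infty_tH^1_x\cap W^{1,\infty}_tH^{-1}_x$ and $a$ is real, we have for $0\le t\le T$
\begin{equation}\label{mass}
\|w(t)\|_2^2=\|w(0)\|_2^2-2\operatorname{Im}\cQ(t)+2\operatorname{Im}\int_0^t\!\!\int_Me\,\bar w.
\end{equation}
Our task is to bound $\cQ$ by a small multiple of $D^2$.

\begin{definition}
Let $S_N=P_N+2P_{<N}$. The normal form transform at frequency $N$ is
\[
\cB_N(g,h)=\int_0^\infty(e^{-sA}P_Ng)(e^{-sA}S_Nh)\,ds.
\]
\end{definition}

Throughout, the integral in $s$ is handled by the same observation. On the range of $P_N$, the operator $e^{-sA}$ has $L^2$ norm at most $e^{-sN^2}$, and it commutes with the linear flow. The integral therefore contributes a factor $N^{-2}$.

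\begin{lem}\label{lem:dec}
Let $b_N\in W^{1,\infty}([0,T];L^1)$ be any family of functions, and let $N_0$ be dyadic. For $0\le t\le T$,
\[
\cQ(t)=\int_0^t\!\!\int_M\bar b\,(P_{\le N_0}w)^2+\sum_{N>N_0}\Big(i\Big[\int_M\bar b_N\cB_N(w,w)\Big]_0^t+\cR_N+\cH_N\Big).
\]
Here the resonance terms and the high-order terms are
\begin{align*}
\cR_N&=\int_0^t\!\!\int_M\Big((\bar b-\bar b_N)P_Nw\,S_Nw-i\,\partial_t\bar b_N\,\cB_N(w,w)\Big),\\
\cH_N&=-\int_0^t\!\!\int_M\bar b_N\big(\cB_N(F,w)+\cB_N(w,F)\big).
\end{align*}
\end{lem}

\begin{proof}
We have $(P_{\le N}w)^2-(P_{<N}w)^2=P_Nw\,S_Nw$. Moreover $P_{\le N}w(t)\to w(t)$ in $H^1$, boundedly in $t$. So we may expand $w^2$ as a telescoping sum inside $\cQ$.

Integration of a total derivative in $s$ gives $\cB_N(Ag,h)+\cB_N(g,Ah)=P_Ng\,S_Nh$. By \eqref{weq},
\[
P_Nw\,S_Nw=i\partial_t\cB_N(w,w)-\cB_N(F,w)-\cB_N(w,F).
\]
In the $N$-th term write $b=(b-b_N)+b_N$. Insert the last identity in the part containing $b_N$ and integrate by parts in time. This is legitimate since $\cB_N(w,w)$ is Lipschitz with values in $L^\infty$.
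\end{proof}

\begin{lem}[Boundary terms and low frequency term]\label{lem:bd}
Suppose that $b_N$ is bounded in $L^\infty_tL^{4/\al}_x$ uniformly in $N$, and that $T\le N_0^{-2}$. Then
\begin{equation}\label{reduce}
|\cQ(t)|\lsm N_0^{\al-2}D^2+\sum_{N>N_0}\big(|\cR_N|+|\cH_N|\big).
\end{equation}
The contribution of $e$ to $\cH_N$ is $O(N^{\al-2}D^2)$.
\end{lem}

\begin{proof}
Use Lemma \ref{lem:B} with $\frac2q=1-\frac\al4$, for which $2-\frac4q=\frac\al2$. The low frequency term is $O(TN_0^\al D^2)$. Also
\[
\Big|\int_M\bar b_N\cB_N(g,h)\Big|\lsm N^{\al-2}\|g\|_2\|h\|_2.
\]
This bounds both the boundary terms and the terms containing $e$.
\end{proof}

\section{General manifolds: the proof of Theorem \ref{thm:gen}}

\subsection{Short-time stability in $L^2$}
In this subsection $0<\al\le1$ and $e_1=e_2=0$.

\begin{prop}\label{prop:gen}
For every $R,\eta>0$ there is $T_0>0$ with the following property. Two energy solutions on $[0,T]$, with $T\le T_0$ and with $H^1$ norms at most $R$, satisfy
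\begin{equation}\label{stab}
\sup_{0\le t\le T}\|u_1(t)-u_2(t)\|_2\le(1+\eta)\|u_1(0)-u_2(0)\|_2.
\end{equation}
\end{prop}

We choose the exponents
\[
m=\frac3\al\ge3,\qquad r=\frac6{3-\al}\in(2,3],\qquad\text{so that}\quad\frac1m+\frac2r=1,
\]
and the approximations
\[
b_N(t)=N^2\int_0^{N^{-2}}b(t+\tau)\,d\tau.
\]
The functions $a,b,b_N$ are bounded in $L^\infty_tL^{4/\al}_x\subset L^\infty_tL^4_x$. Since $L^{4/3}\subset H^{-1}$,
\begin{equation}\label{Fb}
\|f(u_j)\|_{L^\infty_tL^2_x}\lsm1,\qquad\|F\|_{L^\infty_tH^{-1}_x}\lsm D.
\end{equation}

\subsubsection{Time regularity of the potential}

\begin{lem}\label{lem:time}
There is a sequence $(\rho_N)$ with $\|\rho\|_{\ell^m}\lsm1$ such that
\[
\|b-b_N\|_{L^m([0,1]\times M)}+N^{-2}\|\partial_tb_N\|_{L^m([0,1]\times M)}\le N^{-\frac2m}\rho_N.
\]
\end{lem}

\begin{proof}
Let $u$ be $u_1$ or $u_2$, and put $G=(i\partial_t-A)u=\one_{[0,T]}f(u)$. Set $c_K=K\|\Theta_K(u)\|_{L^3(0,2)}$. By \eqref{Fb} and by \eqref{S2} applied to $A^{1/2}u$, we have $\|c\|_{\ell^3}\lsm1$. On $[0,2]\times M$, estimate \eqref{S1} and Lemma \ref{lem:B} give
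\[
\|P_Ku\|_{L^3}\lsm K^{-\frac23}c_K,\qquad
\|\partial_tP_Ku\|_{L^3}\le\|AP_Ku\|_{L^3}+\|P_KG\|_{L^3}\lsm K^{\frac43}c_K.
\]
Use the first bound for $K>N$ and the second for $K\le N$. Then
\[
N^{\frac23}\sup_{0<\tau\le N^{-2}}\|\delta_\tau u\|_{L^3([0,1]\times M)}
\lsm\sum_K\min\Big\{\Big(\frac NK\Big)^{\frac23},\Big(\frac KN\Big)^{\frac43}\Big\}c_K.
\]
By Young's inequality, the right-hand side is bounded in $\ell^3_N$.

The quantity in the lemma is at most $2\sup_{0<\tau\le N^{-2}}\|\delta_\tau b\|_{L^m}$. H\"older continuity gives
\[
\|\delta_\tau b\|_{L^m}\lsm\|\delta_\tau u_1\|_{L^3}^\al+\|\delta_\tau u_2\|_{L^3}^\al.
\]
Since $\al m=3$ and $\frac{2\al}3=\frac2m$, the lemma follows.
\end{proof}

\subsubsection{Resonance terms}

\begin{lem}\label{lem:res}
If $T\le N_0^{-1}$, then $\sum_{N>N_0}|\cR_N|\lsm N_0^{-1/r}D^2$.
\end{lem}

\begin{proof}
Set
\[
x_N=\|\Theta_N(w)\|_{L^r(0,1/N_0)},\qquad
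y_N=\sum_{K\le N}\Big(\frac KN\Big)^{\frac1m}\|\Theta_K(w)\|_{L^r(0,1)}.
\]
By \eqref{S2}, \eqref{Fb} and Young's inequality,
\[
\|x\|_{\ell^r}\lsm N_0^{-1/r}D,\qquad\|y\|_{\ell^r}\lsm D.
\]
Apply \eqref{S1} to $e^{-sA}w$ and recall that $1-\frac2r=\frac1m$. For $N>N_0$ and $s\ge0$ we obtain
\[
\|e^{-sA}P_Nw\|_{L^r([0,T]\times M)}\lsm e^{-sN^2}N^{\frac1m}x_N,\qquad
\|e^{-sA}S_Nw\|_{L^r([0,T]\times M)}\lsm N^{\frac1m}y_N.
\]
Consequently
\[
\|P_Nw\,S_Nw\|_{L^{r/2}}+N^2\|\cB_N(w,w)\|_{L^{r/2}}\lsm N^{\frac2m}x_Ny_N.
\]
Lemma \ref{lem:time} now gives $|\cR_N|\lsm\rho_Nx_Ny_N$. We sum by H\"older's inequality in $\ell^m\times\ell^r\times\ell^r$.
\end{proof}

\subsubsection{High-order terms}

\begin{lem}\label{lem:high}
We have $\sum_N|\cH_N|\lsm TD^2$.
\end{lem}

\begin{proof}
At a fixed time, put $b_N$ and the factor containing $w$ in $L^4$, and the factor containing $F$ in $L^2$. The spatial integral in $\cH_N$ is then bounded by a constant times
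\[
\big(N^{-1}\|P_{\le N}F\|_2\big)\big(N^{-1}\|P_{\le N}w\|_{H^1}\big).
\]
The $\ell^2_N$ norms of these two factors are $O(\|F\|_{H^{-1}})$ and $O(\|w\|_2)$. The claim follows from Cauchy--Schwarz and \eqref{Fb}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:gen}]
For $T\le T_0=N_0^{-2}$, Lemmas \ref{lem:bd}, \ref{lem:res} and \ref{lem:high} give $|\cQ(t)|\le CN_0^{-1/r}D^2$. By \eqref{mass},
\[
D^2\le\|w(0)\|_2^2+2CN_0^{-1/r}D^2.
\]
It suffices to take $N_0$ large in terms of $R$ and $\eta$.
\end{proof}

\subsection{Global well-posedness in $H^1$}\label{sec:H1}
The argument here uses only \eqref{stab} and $\al<2$. The equation is invariant under time translations and under $u(t)\mapsto\bar u(-t)$. Iterating \eqref{stab} with $\eta=1$ therefore shows that two energy solutions on a common interval containing $0$ satisfy
\begin{equation}\label{glob}
\|u(t)-u'(t)\|_2\le2e^{c|t|}\|u(0)-u'(0)\|_2.
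\end{equation}
The constant $c$ depends only on their $H^1$ bounds. In particular, energy solutions are unique.

For existence, solve $i\partial_tu^L=Au^L+P_{\le L}f(u^L)$ with data $P_{\le L}u_0$. These finite-dimensional systems conserve mass and energy. Thus $u^L$ is bounded in $L^\infty(\R;H^1)\cap W^{1,\infty}(\R;H^{-1})$. A subsequence converges in $L^2\cap L^{\al+2}$, locally uniformly in time. The limit $u$ is a global energy solution with constant mass, and $E(u(t))\le E(u_0)$.

Repeat the construction from time $t$, with data $u(t)$. By uniqueness it returns the same solution, so $E(u_0)\le E(u(t))$. Hence the energy is conserved. Since $u$ is continuous in $L^{\al+2}$, the norm $\|u(t)\|_{H^1}$ is continuous. Together with weak continuity, this gives $u\in C(\R;H^1)$. The conservation laws and \eqref{glob} prove (i).

Finally, let $u_{0,n}\to u_0$ in $H^1$ and $t_n\to t$. By \eqref{glob} and interpolation, $u_n(t_n)\to u(t)$ in $L^2\cap L^{\al+2}$ and weakly in $H^1$. The energies converge, so the convergence is strong in $H^1$. This proves continuity of the flow into $C([-T,T];H^1)$.

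\subsection{Global regularity in $H^2$}\label{sec:H2}
Let $u_0\in H^2$. Since $f(u)\in L^\infty_tL^2_x$, Duhamel's formula gives
\begin{equation}\label{start}
\|u(\tau)-u_0\|_2\le C(\|u_0\|_{H^2})\,\tau\qquad\text{for small }\tau>0.
\end{equation}
Apply \eqref{glob} to $u$ and $u(\cdot+\tau)$, and let $\tau\to0$. We find that $v=\partial_tu$ satisfies $\|v(t)\|_2\le C(\|u_0\|_{H^2})e^{c|t|}$ for almost every $t$. The equation $Au=iv-f(u)$ then gives
\begin{equation}\label{ell}
\|u(t)\|_{H^2}\lsm1+\|v(t)\|_2.
\end{equation}
This proves the bound in (ii). By weak continuity it holds for every $t$.

It follows that $u$ is weakly continuous in $H^2$ and that $f(u)\in C(\R;L^2)$. By Duhamel's formula, $u$ is differentiable in $L^2$ at every time. Its derivative $v=-i(Au+f(u))$ is weakly continuous. Applying \eqref{stab} to time translates once more gives
\[
\limsup_{t\to t_0}\|v(t)\|_2\le\|v(t_0)\|_2.
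\]
Hence $v\in C(\R;L^2)$, and then $u\in C(\R;H^2)$. Theorem \ref{thm:gen} is proved.\qed

\section{Zoll manifolds: the proof of Theorem \ref{thm:zoll}}

By Theorem \ref{thm:gen} we may assume $1<\al<2$. After rescaling the metric, the time and the unknown, the geodesic period is $2\pi$. For $0<\beta\le\al$ and $g$ defined on $\R$, set
\[
\|g\|_{N,\beta}=\sup_{|I|\le N^{-\beta}}\|P_Ng\|_{V(I)},\qquad
\|g\|_{Z^s_\beta}=\sup_NN^s\|g\|_{N,\beta}.
\]
These norms become stronger as $\beta$ decreases. We also write $[g]_N=|g|+N^{-1}|\nabla g|$. Space-time norms with no indicated interval are taken over $0\le t\le1$.

\subsection{Linear and bilinear estimates}

\begin{lem}\label{lem:lin}
Let $g=P_Ng$, $h=P_Kh$, $L=\max(N,K)$ and $|I|\le1$. Then
\begin{equation}\label{bil}
\big\|[g]_N[h]_K\big\|_{L^2(I\times M)}\lsm L^\epsilon\min(N,K)(1+|I|L^\beta)^{\frac12}\|g\|_{N,\beta}\|h\|_{K,\beta}.
\end{equation}
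Moreover, for $\frac{10}3\le r<\infty$ and $4\le p\le\infty$,
\begin{equation}\label{lin}
\|g\|_{L^r_xL^4_t}\lsm N^{\frac32-\frac4r+2\beta}\|g\|_{N,\beta},\qquad
\|g\|_{L^p_{t,x}}\lsm N^{2-\frac6p+2\beta}\|g\|_{N,\beta}.
\end{equation}
\end{lem}

\begin{proof}
We first treat free waves, by the counting argument of \cite{BGT05a}. Assign each eigenvalue of $-\Delta$ to a nearest $\mu_k$ from Lemma \ref{lem:Z}, and let $\Pi_k$ be the resulting projections.

If $X$ is a smooth vector field, its iterated commutators with $\sqrt A$ are pseudodifferential operators of order one. Hence $\|(\sqrt A-k)^3X\Pi_k\|_{L^2\to L^2}\lsm\jb k$, and
\[
\|\Pi_{k'}X\Pi_k\|_{L^2\to L^2}\lsm\jb k\jb{k-k'}^{-3}.
\]
Summing over $k'$, we see that the bilinear bound in Lemma \ref{lem:cl} remains true with $\jb k^{-1}X\Pi_k$ in place of $\Pi_k$. The same applies to the second factor.

Let $\tilde A=\sum_k\mu_k\Pi_k$. Each $16\mu_k$ is the square of an integer. By the divisor bound, $\mu_k+\mu_l$ takes any given value for at most $O(L^\epsilon)$ pairs with $k,l\lsm L$. Parseval's identity on $[0,32\pi]$ gives, for such indices,
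\[
\Big\|\sum_{k,l}c_kd_le^{-it(\mu_k+\mu_l)}\Big\|_{L^2_t}^2\lsm L^\epsilon\sum_{k,l}|c_k|^2|d_l|^2.
\]
Apply this at each $x\in M$, and then use Lemma \ref{lem:cl}. For the linear estimate take $d_l=c_l$ and use Minkowski's inequality. For $\phi=P_N\phi$ and $\psi=P_K\psi$ of unit $L^2$ norm, we get
\begin{equation}\label{free}
\big\|[e^{-it\tilde A}\phi]_N[e^{-it\tilde A}\psi]_K\big\|_{L^2_{t,x}}\lsm L^\epsilon\min(N,K),\qquad
\|e^{-it\tilde A}\phi\|_{L^r_xL^4_t}\lsm N^{\frac32-\frac4r+\epsilon}.
\end{equation}
The operator $A-\tilde A$ is bounded and is a function of $A$. Expanding $e^{-it(A-\tilde A)}$ in its power series shows that \eqref{free} holds with $A$ in place of $\tilde A$. By translation it holds on every unit interval.

We now pass to general functions. The product in \eqref{free} is $O(L^2)$ in $L^\infty_tL^2_x$. After increasing $\epsilon$, its bound therefore holds in $L^q_tL^2_x$ for some $q>2$. Summing $q$-th powers extends this bound to pairs of $q$-atoms. The second estimate in \eqref{free} extends to $3$-atoms by Minkowski's inequality, since $3\le\min(r,4)$. By Lemma \ref{lem:UV}, both estimates hold on any interval $J$ with $|J|\le1$, for functions of unit $V(J)$ norm.

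To obtain \eqref{bil}, cut $I$ into at most $1+|I|L^\beta$ intervals of length at most $L^{-\beta}$, and sum the squares. For the first estimate in \eqref{lin}, cut $[0,1]$ into $O(N^\beta)$ intervals and take $\epsilon=\beta$. The second follows by interpolating the case $r=4$ with Lemma \ref{lem:B}.
\end{proof}

\subsection{Iterative improvement of the time scale}
Given $u_1,u_2$ as in \eqref{setting}, we call a potential \emph{admissible} if it has the form $V=G(u_1,u_2)$, where $G$ is $C^1$ and
\[
|G(z)|\lsm|z|^\al,\qquad|\nabla G(z)|\lsm|z|^{\al-1}.
\]
The potentials $a$, $b$ and $|u_j|^\al$ are admissible. Put
\[
U=\sum_{j=1,2}\sum_K|P_Ku_j|.
\]
This function dominates $|u_j|$ and every $|P_{\le L}u_j|$.

\begin{lem}\label{lem:pot}
Suppose that $\|u_j\|_{Z^1_\beta}\lsm1$ for $j=1,2$, and let $V$ be admissible. Let $N\le L$, and let $g=P_Ng$ and $h=P_Lh$ satisfy $\|g\|_{N,\beta},\|h\|_{L,\beta}\le1$. For $|I|\le1$,
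\begin{align}
\|U[g]_N\|_{L^2(I\times M)}&\lsm N^\epsilon(1+|I|N^\beta)^{\frac12},\label{Ug}\\
\int_I\Big|\int_MVgh\Big|\,dt&\lsm\frac NL\,L^\epsilon(1+|I|L^\beta)^{\frac\al2}|I|^{1-\frac\al2}.\label{Vgh}
\end{align}
In \eqref{Vgh}, either of $g,h$ may be replaced by its complex conjugate.
\end{lem}

\begin{proof}
Write $\Lambda_K=(1+|I|K^\beta)^{1/2}$. By \eqref{bil},
\[
\big\|[P_Ku_j]_K[g]_N\big\|_{L^2(I\times M)}\lsm\frac{\min(K,N)}K\max(K,N)^\epsilon\Lambda_{\max(K,N)}.
\]
For $K\ge K'$ we have $\Lambda_K\le(K/K')^{\beta/2}\Lambda_{K'}$, and $\beta/2<1$. So we may sum over $K$, which proves \eqref{Ug}. The same summation gives
\begin{equation}\label{Wg}
\|W_L[g]_N\|_{L^2(I\times M)}\lsm\frac NLL^\epsilon\Lambda_L,\qquad
W_L:=\sum_{j=1,2}\sum_K\min\Big(\frac KL,1\Big)[P_Ku_j]_K.
\end{equation}

Let $V_L=G(P_{\le L}u_1,P_{\le L}u_2)$. Then
\[
|V_L|\lsm U^\al,\qquad|V-V_L|+L^{-1}|\nabla V_L|\lsm U^{\al-1}W_L.
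\]
Write $h=L^{-2}Ah'$, where $h'=P_Lh'$ and $\|h'\|_{L,\beta}\le1$. Put $H=[h]_L+[h']_L$. Integrating by parts once in the term containing $V_L$, we get
\[
\Big|\int_MVgh\Big|\lsm\int_M\Big(W_L+\frac NLU\Big)[g]_N\cdot U^{\al-1}H.
\]
This bound is unchanged by conjugations. By \eqref{Ug} and \eqref{Wg}, the first factor has $L^2(I\times M)$ norm $O(\frac NLL^\epsilon\Lambda_L)$. For the second, H\"older's inequality and \eqref{Ug} give
\[
\|U^{\al-1}H\|_{L^2(I\times M)}\le\|UH\|_{L^2(I\times M)}^{\al-1}\|H\|_{L^2(I\times M)}^{2-\al}\lsm L^\epsilon\Lambda_L^{\al-1}|I|^{1-\frac\al2}.
\]
Multiplying the two bounds proves \eqref{Vgh}.
\end{proof}

\begin{lem}\label{lem:it}
Suppose that $\|u_j\|_{Z^1_\beta}\lsm1$ for $j=1,2$, and let $V,V'$ be admissible. Let $s\in\{0,1\}$, $0<\beta'\le\beta$ and $\al\beta/2<1+s$. If $z\in L^\infty(\R;H^1)$ solves
\[
(i\partial_t-A)z=\one_{[0,T]}(Vz+V'\bar z+e),
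\]
then for every $N$,
\begin{equation}\label{it}
N^s\|z\|_{N,\beta'}\lsm\|z\|_{L^\infty_tH^s_x}+N^s\|e\|_{L^1([0,T];L^2)}+N^{\frac{\al\beta}2-\beta'+\epsilon}\|z\|_{Z^s_\beta}.
\end{equation}
\end{lem}

\begin{proof}
Fix $I$ with $|I|\le N^{-\beta'}$, and times $t_0<\dots<t_n$ in $I$. By Duhamel's formula and duality in $\ell^2(L^2)$, there is a $2$-atom $\phi=P_N\phi$ such that
\[
\Big(\sum_j\big\|P_N\big(\tilde z(t_{j+1})-\tilde z(t_j)\big)\big\|_2^2\Big)^{\frac12}
=\Big|\int_{I\cap[0,T]}\int_M(Vz+V'\bar z+e)\bar\phi\Big|.
\]
The source $e$ contributes at most $\|e\|_{L^1([0,T];L^2)}$. In the other terms, decompose $z=\sum_KP_Kz$ and apply \eqref{Vgh}, using $\|\phi\|_{N,\beta}\le3$. For $L\ge N$ we have
\[
(1+|I|L^\beta)^{\frac\al2}|I|^{1-\frac\al2}\lsm N^{-\beta'}L^{\frac{\al\beta}2}.
\]
Hence these terms are bounded by a constant times
\[
N^{-\beta'}\Big(\sum_{K\le N}\frac KNN^{\frac{\al\beta}2+\epsilon}K^{-s}+\sum_{K>N}\frac NKK^{\frac{\al\beta}2+\epsilon-s}\Big)\|z\|_{Z^s_\beta}.
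\]
The second sum converges because $\al\beta/2<1+s$. Both sums are $O(N^{\al\beta/2+2\epsilon-s})$, and \eqref{it} follows.
\end{proof}

\begin{prop}\label{prop:Z}
Let $u$ be an energy solution of \eqref{eq:A} on $[0,T]$, $T\le1$, with $H^1$ norm at most $R$. For every $0<\kappa\le\al$, its extension satisfies $\|u\|_{Z^1_\kappa}\le C(R,\kappa)$.
\end{prop}

\begin{proof}
Since $f(u)$ is bounded in $L^{4/(1+\al)}$, Lemma \ref{lem:B} gives $\|P_Nf(u)\|_2\lsm N^{\al-1}$. So the total variation of $P_N\tilde u$ on an interval of length $N^{-\al}$ is $O(N^{-1})$. Thus $\|u\|_{Z^1_\al}\lsm1$.

Suppose that $\|u\|_{Z^1_\beta}\lsm1$ for some $\beta\le\al$. Apply Lemma \ref{lem:it} with
\[
z=u_1=u_2=u,\quad V=|u|^\al,\quad V'=e=0,\quad s=1,\quad\beta'=\frac{2+\al}4\beta.
\]
Here $\al\beta/2<\beta'<2$, so we obtain $\|u\|_{Z^1_{\beta'}}\lsm1$. Since $\frac{2+\al}4<1$, finitely many steps bring the exponent below $\kappa$.
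\end{proof}

\subsection{Short-time stability in $L^2$}
We first fix the parameters. Since $\frac78+\frac{\al-1}8<1$, we can choose
\[
\frac{10}3<r<\frac{24}7,\qquad\frac{10}3<q<8,\qquad\frac3r+\frac{\al-1}q\le1.
\]
Let $p=2\al+2\in(4,6)$. Choose $0<\kappa<1$ so small that
\begin{equation}\label{par}
\sigma:=\frac32-\frac4r+2\kappa<\frac13,\quad
\frac32-\frac4q+2\kappa<1,\quad
\zeta:=2-\frac6p+2\kappa<1,\quad
3\kappa\le(2-\al)^2.
\end{equation}

\begin{prop}\label{prop:zoll}
Assume \eqref{setting} and $\|u_j\|_{Z^1_\kappa}\le R$ for $j=1,2$. There is $\delta=\delta(\al)>0$ such that, whenever $T\le N_0^{-2}$,
\[
\sup_{0\le t\le T}|\cQ(t)|\lsm N_0^{-\delta}D^2.
\]
\end{prop}

\begin{proof}
\emph{1) Bounds for $w$ and $U$.} The norm $\|w\|_{Z^0_\kappa}$ is finite by assumption. Apply Lemma \ref{lem:it} to \eqref{weq}, with $s=0$ and $\beta=\beta'=\kappa$. For all $N$ above some $N_1=N_1(R)$, it gives
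\[
\|w\|_{N,\kappa}\le CD+\tfrac12\|w\|_{Z^0_\kappa}.
\]
For $N\le N_1$, the bound $\|P_N(aw+b\bar w)\|_2\lsm N^\al\|w\|_2$ gives $\|w\|_{N,\kappa}\lsm D$ directly. Therefore
\begin{equation}\label{wZ}
\|w\|_{Z^0_\kappa}\lsm D.
\end{equation}
By \eqref{lin}, for $s\ge0$,
\begin{equation}\label{wS}
\|e^{-sA}S_Nw\|_{L^r_xL^4_t}\lsm N^\sigma D,\qquad\|e^{-sA}S_Nw\|_{L^p_{t,x}}\lsm N^\zeta D.
\end{equation}
The same bounds hold for $e^{-sA}P_Nw$, with an extra factor $e^{-sN^2}$. Similarly, \eqref{lin} and \eqref{par} give
\begin{equation}\label{US}
\|U\|_{L^q_xL^4_t}+\|U\|_{L^p_{t,x}}\lsm1.
\end{equation}
In particular $\|f(u_j)\|_{L^2_{t,x}}\lsm1$.

\emph{2) Resonance terms.} Define $b_N$ by replacing $u_j$ with $P_{\le N}u_j$ in the formula for $b$. This family satisfies the assumptions of Lemmas \ref{lem:dec} and \ref{lem:bd}, and $|b_N|\lsm U^\al$. On $[0,T]$, the chain rule and \eqref{setting} yield
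\[
|b-b_N|+N^{-2}|\partial_tb_N|\lsm U^{\al-1}(\Gamma_N+\Gamma_N'),
\]
where
\[
\Gamma_N=\sum_j\big(|P_{>N}u_j|+N^{-2}|AP_{\le N}u_j|\big),\qquad
\Gamma_N'=N^{-2}\one_{[0,T]}\sum_j|P_{\le N}(f(u_j)+e_j)|.
\]
By \eqref{lin} and \eqref{US},
\[
\|\Gamma_N\|_{L^r_xL^4_t}\lsm N^{\sigma-1},\qquad\|\Gamma_N'\|_{L^2_{t,x}}\lsm N^{-2}.
\]
For the term with $\Gamma_N$, apply H\"older's inequality first in time, where $\frac34+\frac{\al-1}4<1$, and then in space, where $\frac3r+\frac{\al-1}q\le1$. For the term with $\Gamma_N'$, apply it in space-time, where $\frac12+\frac2p+\frac{\al-1}p=1$. With \eqref{wS} and \eqref{US}, we find
\begin{equation}\label{RZ}
|\cR_N|\lsm\big(N^{3\sigma-1}+N^{2\zeta-2}\big)D^2.
\end{equation}

\emph{3) High-order terms.} We claim that for admissible $V$,
\begin{equation}\label{claim}
\|P_{\le N}(Vw)\|_{L^2_{t,x}}\lsm ND.
\end{equation}
Take a dyadic $L\sim N^{3/(2-\al)}$. By \eqref{Ug} and \eqref{wZ}, $\|UP_{\le L}w\|_{L^2_{t,x}}\lsm L^\kappa D$. Also $|V|\lsm(|u_1|+|u_2|)^{\al-1}U$, and $u_j$ is bounded in $L^\infty_tL^4_x$. Hence Lemma \ref{lem:B} and the last condition in \eqref{par} give
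\[
\|P_{\le N}(VP_{\le L}w)\|_{L^2_{t,x}}\lsm N^{\al-1}\|VP_{\le L}w\|_{L^2_tL^{4/(1+\al)}_x}\lsm N^{\al-1}L^\kappa D\lsm ND.
\]
For the remaining frequencies, note that $V$ is bounded in $L^\infty_tW^{1,4/(1+\al)}_x$ by the chain rule. Moreover $W^{1,4/(1+\al)}\subset H^{2-\al}$. For $\psi=P_{\le N}\psi$ we thus have
\[
\|V\psi\|_{H^{2-\al}}\lsm\|\psi\|_{W^{1,\infty}}\lsm N^3\|\psi\|_2.
\]
By duality, $\|P_{\le N}(VP_{>L}w)\|_2\lsm N^3L^{\al-2}\|w\|_2\lsm D$. This proves \eqref{claim}. Since $\bar V$ is also admissible, the claim holds for $V\bar w$ as well.

In $\cH_N$, put the factor containing $aw+b\bar w$ in $L^2_{t,x}$, the factor containing $w$ in $L^p_{t,x}$, and $b_N$ in $L^{p/\al}_{t,x}$. The source $e$ is covered by Lemma \ref{lem:bd}. We obtain
\begin{equation}\label{HZ}
|\cH_N|\lsm\big(N^{\zeta-1}+N^{\al-2}\big)D^2.
\end{equation}
All exponents in \eqref{RZ} and \eqref{HZ} are negative. Inserting these bounds into \eqref{reduce} proves the proposition.
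\end{proof}

\subsection{Global well-posedness in $H^1$ and regularity in $H^2$}

\begin{proof}[\bf Proof of Theorem \ref{thm:zoll}]
By Proposition \ref{prop:Z}, any two energy solutions satisfy the hypotheses of Proposition \ref{prop:zoll}, with $R$ depending only on their $H^1$ bounds. Identity \eqref{mass} then gives \eqref{stab}. So Section \ref{sec:H1} applies without change. In Section \ref{sec:H2}, the assumption $\al\le1$ was used only for \eqref{start} and \eqref{ell}. We now prove these two estimates for $1<\al<2$.

Let $u_0\in H^2$. On $[0,T]$ with $T=\tau$, compare $u_1=u$ with the constant function $u_2=u_0$. The latter satisfies \eqref{setting} with $e_2=-Au_0-f(u_0)\in L^2$. Its extension obeys
\[
\|P_N(\tilde u_2(t)-\tilde u_2(t'))\|_2^2\lsm\min(1,N^2|t-t'|)^2\|P_Nu_0\|_2^2\lsm N^{-2}|t-t'|\,\|u_0\|_{H^2}^2.
\]
Hence $\|u_2\|_{Z^1_\kappa}\lsm\|u_0\|_{H^2}$, and Proposition \ref{prop:zoll} applies. Put $X=\|w\|_{L^\infty_tL^2_x}$ and $Y=\tau\|e_2\|_2$. Since $w(0)=0$, identity \eqref{mass} gives, for small $\tau$,
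\[
X^2\le\tfrac14(X+Y)^2+2XY.
\]
Thus $X\lsm Y$, which is \eqref{start}.

For \eqref{ell}, fix a time at which $Au+f(u)=iv\in L^2$. Test this equation against $g_n=\min(|u|,n)^\al u\in H^1$ and take real parts. Since $\operatorname{Re}(\nabla u\cdot\nabla\bar g_n)\ge0$,
\[
\|g_n\|_2^2\le\operatorname{Re}\int_Mf(u)\bar g_n\le\|v\|_2\|g_n\|_2.
\]
Letting $n\to\infty$ gives $\|f(u)\|_2\le\|v\|_2$. Therefore $\|Au\|_2\le2\|v\|_2$, and the proof is complete.
\end{proof}

\end{document}
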